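\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\hh}{\mathfrak h}

\begin{document}

\title[Trilinear decay beyond one quarter]{Decay beyond the exponent $1/4$ for trilinear oscillatory integrals of convolution type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that non-degenerate trilinear oscillatory forms of convolution type on $\mathbb R^2$ are $O(\lambda^{-11/36+\epsilon})$ on $L^\infty\times L^\infty\times L^\infty$, improving the bound $O(\lambda^{-1/4})$ of Gressman and Xiao. For an arbitrary real analytic phase we define a height $\hh$. We show that the optimal decay exponent equals $1/\hh$ when $\hh\ge4$ and exceeds $1/4$ when $\hh<4$.
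\end{abstract}

\maketitle

\section{Introduction}

Christ, Li, Tao and Thiele \cite{CLTT} established power decay for a large class of multilinear oscillatory integrals, but the optimal powers are known in few cases. The simplest of their forms that is not bilinear is
\begin{equation}\label{form}
\Lambda(f,g,h)=\iint e^{i\lambda S(x,y)}f(x)g(y)h(x+y)\phi(x,y)\,dx\,dy,
\end{equation}
with $S$ real, $\phi\in C_c^\infty$ and $\lambda\ge2$. We write $\|\Lambda\|$ for its norm on $L^\infty\times L^\infty\times L^\infty$. Adding $S_1(x)+S_2(y)+S_3(x+y)$ to the phase does not change this norm, so the decay is governed by
\[
P=DS,\qquad D=\partial_x\partial_y(\partial_x-\partial_y).
\]

For non-vanishing $P$, Li \cite{Li} obtained the decay $\lambda^{-1/6}$ on $L^2\times L^2\times L^2$. Sharp $L^2$ bounds for degenerate phases are due to Xiao \cite{X} and Deng, Shi and Yan \cite{DSY}. Gressman and Xiao \cite{GX} showed that $\|\Lambda\|\lesssim\lambda^{-1/4}$ when $P$ does not vanish, and drew attention to the gap between $1/4$ and the sublevel set exponent $1/3$. Christ \cite[\S2]{Ch} notes that the optimal exponent is unknown even for cubic $S$. To our knowledge the exponent $1/4$ has not been improved. The following theorem closes two thirds of the gap.

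\begin{theorem}\label{nondeg}
If $S$ is smooth and $DS\ne0$ on the support of $\phi$, then for every $\epsilon>0$,
\[
\|\Lambda\|\lesssim\lambda^{-\frac{11}{36}+\epsilon}.
\]
\end{theorem}

We do not reach $1/3$, and we do not claim that $11/36$ is optimal.

Now let $S$ be real analytic near the origin with $P\not\equiv0$. Let $P_{n-3}$, of degree $n-3$, be the lowest homogeneous part of $P$. The main theorem of \cite{GX} states that
\begin{equation}\label{GXmain}
\|\Lambda\|\lesssim\lambda^{-1/\max\{4,\,\kappa+2,\,n/2\}}
\end{equation}
up to at most two factors of $\log\lambda$, where $\kappa$ is determined by multiplicities of roots associated with the Newton polygons of $P$. It is shown there to be sharp when $n\ge9$ and $\kappa+2\le n/2$.

Our main theorem needs a few definitions. \emph{Admissible coordinates} are obtained by choosing two of $x,y,-x-y$, in either order, and possibly changing both signs. They preserve the shape of \eqref{form}, and they preserve $D$ up to sign. An \emph{arc} is a curve $y=\gamma(x)$, $x>0$, in admissible coordinates, where $\gamma$ is a convergent real Puiseux series of order $m\in[1,\infty]$ with $\gamma'(0)\ne-1$. For real $k\ge1$ put
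\begin{align*}
\nu_\gamma(k)&=\min\{i+kj:\ x^iy^j\text{ occurs in }P(x,\gamma(x)+y)\},\\
H_\gamma(k)&=\nu_\gamma(k)+3k+1-\min\{k,m\}.
\end{align*}
By analogy with Varchenko's height for scalar integrals, define
\[
\hh=\sup_{\gamma,\,k}\frac{H_\gamma(k)}{1+k}.
\]
Let $\mu=1$ if for some arc the supremum is attained on a non-trivial interval of $k$, and $\mu=0$ otherwise. A generic line has $H_\gamma(k)=n-3+3k$, so $\hh\ge\max\{3,n/2\}$. Finiteness of $\hh$ follows from \eqref{nu} below. We call $S$ \emph{non-characteristic} if none of $x,y,x+y$ divides $P_{n-3}$.

\begin{theorem}\label{main}
Let $S$ be as above, let $\phi$ be supported sufficiently near the origin, and let $\epsilon>0$.
\begin{enumerate}
\item (Sharp exponents)
\begin{enumerate}
\item If $\hh>4$, or if $S$ is non-characteristic and $\hh>\frac{36}{11}$, then
\[\|\Lambda\|\lesssim\lambda^{-1/\hh}(\log\lambda)^\mu.\]
\item If $\hh=4$, then $\|\Lambda\|\lesssim\lambda^{-1/4}(\log\lambda)^{\mu+1}$.
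\end{enumerate}
\item (Remaining cases)
\begin{enumerate}
\item If $S$ is non-characteristic and $\hh\le\frac{36}{11}$, then $\|\Lambda\|\lesssim\lambda^{-\frac{11}{36}+\epsilon}$.
\item If $\hh<4$, then $\|\Lambda\|\lesssim\lambda^{-\frac{19}{8\hh+44}+\epsilon}$, and $\frac{19}{8\hh+44}>\frac14$.
\end{enumerate}
\item (Optimality) Suppose that $\phi\ge0$, $\phi(0)>0$ and $\|\Lambda\|\lesssim\lambda^{-\delta}(\log\lambda)^b$ with $b\ge0$. Then $\delta\le1/\hh$, and $b\ge\mu$ if $\delta=1/\hh$.
\end{enumerate}
\end{theorem}

Thus for every phase the exponent is either optimal or larger than any exponent in \eqref{GXmain}. Here are two illustrations.

If $P=(y-x)^2+x^4$, then $H_\gamma(k)\le\min\{2k,4\}+3k$, with equality for $\gamma(x)=x$. Hence $\hh=10/3$ and $\mu=0$. The sharp rate is $\lambda^{-3/10}$, whereas \eqref{GXmain} gives the exponent $1/5$.

Next let $P_{n-3}$ be generic, meaning that $S$ is non-characteristic and all real linear factors are simple. If there is such a factor, then $H_\gamma(k)\le n-4+4k$, with equality along a zero curve of $P$. So $\hh=\max\{4,n/2\}$, and $\mu=1$ only for $n=8$. For $4\le n\le8$ this removes a logarithm from the bound in \cite{GX}. If there is no real factor, then $\hh=\max\{3,n/2\}$ and $\mu=0$, which for $n=7$ gives the sharp rate $\lambda^{-2/7}$. The only generic cases left open are $n=3$, and $n=5$ with $P_2$ definite.

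Theorem \ref{nondeg} and a local version of it are proved in Section \ref{s2}. On squares of side $\lambda^{-1/3}$, the form becomes an integral of three Fourier extensions from the parabola. Their wave packets interact through a planar incidence problem, which for cubic $S$ is that of horizontal lines in the Heisenberg group (compare \cite{FOP}). Phase space decompositions were applied to related forms by Christ \cite{Ch}. The strategy of combining refined decoupling with a two-ends Furstenberg inequality is due to Wang and Wu \cite{WW}; see also \cite{Wu}. We add a high--low argument in the spirit of Guth, Solomon and Wang \cite{GSW}. Section \ref{s3} decomposes a neighborhood of the origin along the roots of $P$, as in \cite{PS,X,GX}. Section \ref{s4} completes the proof of Theorem \ref{main}.

\subsection*{Notation}
Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $S$, $\phi$ and fixed small parameters, but never on $\lambda$, $f$, $g$ or $h$.

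\section{The non-degenerate case and its local form}\label{s2}

Let $\Lambda_\cR$ denote \eqref{form} with the integration restricted to $\cR$. Theorem \ref{nondeg} follows from the next result by covering the support of $\phi$ with small squares.

\begin{theorem}\label{local}
Let $\cR$ be an axis-parallel $L\times W$ rectangle with $W\lesssim L$. Suppose that on its concentric double, for all $i,j\ge0$,
\[
|DS|\ge\beta,\qquad|\partial_x^i\partial_y^jDS|\le C_{ij}\beta L^{-i}W^{-j},\qquad|\partial_x^i\partial_y^j\phi|\le C_{ij}L^{-i}W^{-j}.
\]
Then for $0<\theta<11/36$, with a constant depending only on $\theta$ and the constants in the hypotheses,
\[
\|\Lambda_\cR\|\lesssim LW\min\{1,\ (\lambda\beta LW^2)^{-1/4},\ (\lambda\beta W^3)^{-\theta}\}.
\]
\end{theorem}

The first bound is trivial. The indicator function of $\cR$ can be absorbed into $f$ and $g$, so the second follows from the estimate
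\[
|\Lambda_\cR(f,g,h)|\lesssim(\lambda\beta)^{-1/4}\|f\|_{8/3}\|g\|_2\|h\|_{8/3}
\]
of \cite[Corollary 2.2]{GX}.

For the third, cut $\cR$ into $O(L/W)$ rectangles of diameter at most $cW$ and rescale. It then suffices to prove $\|\Lambda\|\lesssim\lambda^{-\theta}$ for large $\lambda$ in the following situation: $\phi$ is supported in $[-\frac14,\frac14]^2$, and on $[-20,20]^2$ we have $|DS|\ge1$ and uniform bounds for the derivatives of $DS$ and $\phi$. We may also assume that the derivatives of $S$ are uniformly bounded. Indeed, integrating $DS$ from the two axes and from the diagonal gives such a phase, and it differs from $S$ by a sum $S_1(x)+S_2(y)+S_3(x+y)$.

\subsection{Tools}
Fix $\chi_0\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and set
\[
Ef(t,s)=\int f(z)\chi_0(z)e^{i(tz+sz^2/2)}\,dz.
\]
We use Plancherel's theorem in $t$ and the Strichartz estimate $\|Ef\|_6\lesssim\|f\|_2$. Sums over separated values of $s$ are converted to integrals by the Sobolev inequality
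\begin{equation}\label{sob}
|Ef(t,s)|^6\lesssim\int_{|s'-s|\le1}\big(|Ef|^6+|E(z^2f)|^6\big)(t,s')\,ds'.
\end{equation}

Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{j\in\ZZ}\chi(\cdot-j)^2=1$. For $R\ge1$, the functions
\[
\varphi_{u,\xi}(z)=2^{-1/2}R^{1/4}\chi(R^{1/2}(z-u))e^{-i\xi z},\qquad(u,\xi)\in R^{-1/2}\ZZ\times\pi R^{1/2}\ZZ,
\]
form a Parseval frame. Only $|u|\le4$ will occur. For $|s|\lesssim R$ and every $j$, integration by parts gives
\begin{equation}\label{decay}
|E\varphi_{u,\xi}(t,s)|\lesssim_jR^{-1/4}\big(1+R^{-1/2}|t+su-\xi|\big)^{-j}.
\end{equation}

We need two deep results. The first is refined decoupling, due to Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW} and independently to Du and Zhang. Summed over the $R$-balls of a strip, it reads as follows in our normalization.

\begin{cited}\label{dec}
Let $\epsilon,\delta>0$, and let $f=\sum c_{u,\xi}\varphi_{u,\xi}$ be a finite sum with all $|c_{u,\xi}|^2\sim e$. Let $Y\subset\{|s|\lesssim R\}$ be a union of $R^{1/2}$-squares, each meeting at most $T$ of the corresponding tubes $\{|t+su-\xi|\le R^{1/2+\delta}\}$, where $T\ge1$. Then
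\[
\int_Y|Ef|^6\lesssim_{\epsilon,\delta}R^\epsilon T^2e^2\sum|c_{u,\xi}|^2.
\]
The same holds with any other fixed smooth cutoff in place of $\chi_0$.
\end{cited}

The second is the two-ends Furstenberg inequality. Wang and Wu \cite{WW} proved it for lines, using the Furstenberg set estimate of \cite{OS,RW}. We use the version for curves from the preprint of O'Regan, Wu and Yi \cite{OWY}, which is the case $t=1$ of their main theorem.

\begin{cited}\label{furst}
Let $\epsilon>0$ and $0<\epsilon_2<\epsilon_1<1$. Let $\mathcal F$ be a $\Delta$-separated subset of the unit ball of $C^2[-2,2]$ with $O(r/\Delta)$ elements in each ball of radius $r\ge\Delta$. Assume that
\[
\inf\big(|\Gamma_1-\Gamma_2|+|\Gamma_1'-\Gamma_2'|\big)\gtrsim\|\Gamma_1-\Gamma_2\|_{C^2}\qquad(\Gamma_1,\Gamma_2\in\mathcal F).
\]
For each $\Gamma\in\mathcal F$, let $Y(\Gamma)$ be a set of at least $T$ dyadic $\Delta$-squares in $[-1,1]^2$ that meet the graph of $\Gamma$. Suppose that each ball of radius $\Delta^{\epsilon_1}$ meets $O(\Delta^{\epsilon_2}\#Y(\Gamma))$ of them. Then
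\[
\#\bigcup_{\Gamma}Y(\Gamma)\gtrsim_{\epsilon,\epsilon_1,\epsilon_2}\Delta^{\epsilon+\epsilon_1/2}\,\Delta^{1/2}T^{3/2}\,\#\mathcal F.
\]
\end{cited}

Theorem \ref{furst} also applies to bounded families in $C^2$, and to squares within $O(\Delta)$ of the graphs. To see this, contract vertically by a constant and replace each square by a nearby one.

\subsection{Reduction to a bilinear inequality}
Let $N$ be large, and let $\Psi$ be a real function on $[-10N,10N]^2$ with
\begin{equation}\label{Psi}
|\Psi_{xy}|\ge1,\qquad|\partial^\alpha\Psi_{xy}|\le C_\alpha N^{-|\alpha|}.
\end{equation}
Let $I_1,I_2\subset[-N,N]$ be intervals of lengths $R_1,R_2\ge1$, and put $R=\max\{R_1,R_2\}$. Consider functions $f_a,g_b\in L^2[-3,3]$ indexed by the integers $a\in I_1$ and $b\in I_2$. We call them \emph{normalized} if $|f_a|^2$ and $|g_b|^2$ have average at most $1$ on every interval of length at least $R^{-1/2}$. Define
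\begin{gather*}
F(a,b,t)=Ef_a\big(t+\Psi(a,b),\Psi_x(a,b)\big),\qquad G(a,b,t)=Eg_b\big(t,-\Psi_y(a,b)\big),\\
\cB=\sum_{a,b}\int|FG|^{3/2}\,dt,\qquad M=\sum_a\|f_a\|_2^2+\sum_b\|g_b\|_2^2.
\end{gather*}

\begin{proposition}\label{bil}
For normalized data and every $\epsilon>0$, we have $\cB\lesssim N^{1/12+\epsilon}M$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{local}, assuming Proposition \ref{bil}]
Put $N=\lambda^{1/3}$ and $\Sigma=N^3S(\cdot/N)$. Then
\[
\Lambda=N^{-2}\int_{\Pi}e^{i\Sigma}f_1(x_1)f_2(x_2)f_3(x_3)\phi(\cdot/N)\,dx_1dx_2,
\]
where $\Pi=\{x_1+x_2+x_3=0\}$ and $|f_j|\le1$. Take a smooth partition of unity by translates, indexed by $\mathbf a\in\Pi\cap\ZZ^3$, whose pieces are supported where all the $u_j=x_j-a_j$ lie in $[-2,2]$. The forms $u_1^2,u_2^2,u_3^2$ span the quadratic forms on $\Pi$. So the second order Taylor polynomial of $\Sigma$ at $\mathbf a$ can be written as
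\[
\Sigma(\mathbf a)+\sum_j\big(\ell_j(\mathbf a)u_j+\tfrac12s_j(\mathbf a)u_j^2\big).
\]

Absorb the Taylor remainder into the amplitude. The new amplitude has bounded derivatives, so its Fourier transform in $(u_1,u_2)$ is $O((1+|(k_1,k_2)|)^{-3})$, uniformly in $\mathbf a$. Apply Fourier inversion to the amplitude and to the constraint $u_1+u_2+u_3=0$. This gives
\[
|\Lambda|\lesssim N^{-2}\sup_{k_1,k_2}\sum_{\mathbf a}\int|F_1F_2F_3|\,dt,\qquad F_j=Ef_{j,a_j}(t+\ell_j,s_j),
\]
where $f_{j,a}(u)=f_j(a+u)e^{ik_ju}$ on $[-3,3]$ and $k_3=0$.

By H\"older's inequality, the sum is at most $\prod_{i<j}(\sum_{\mathbf a}\int|F_iF_j|^{3/2})^{1/3}$. In the coordinates $(x,y)=(x_i,x_j)$ let $\Psi=\Sigma_x-\Sigma_y$. Then
\[
\ell_i-\ell_j=\Psi,\qquad s_i=\Psi_x,\qquad s_j=-\Psi_y,\qquad\Psi_{xy}=\pm D\Sigma.
\]
After a translation in $t$, each of the three sums is bounded by an expression $\cB$ with $M\lesssim N$. Hence $|\Lambda|\lesssim N^{-2+13/12+\epsilon}=\lambda^{-11/36+\epsilon/3}$.
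\end{proof}

The rest of this section proves Proposition \ref{bil}.

\subsection{Induction on scales}
Let $\cK(R_1,R_2)$ be the best constant in $\cB\le\cK M$, over all intervals of these lengths and all normalized data. Exchanging $x$ with $y$ and $\Psi$ with $-\Psi$ exchanges the roles of $f$ and $g$. So we may suppose that $R=R_1\ge R_2$.

For fixed $b$, the numbers $\Psi_y(a,b)$ are $1$-separated. H\"older's inequality, Plancherel's theorem, \eqref{sob} and the Strichartz estimate therefore give
\begin{equation}\label{base}
\cB\le\sum_b\Big(\sum_a\int|F|^2\Big)^{\frac34}\Big(\sum_a\int|G|^6\Big)^{\frac14}\lesssim M^{\frac34}\sum_b\|g_b\|_2^{\frac32}\lesssim R_2\min\{M,M^{\frac32}\}.
\end{equation}

Fix a small $\eta>0$, and put $K=\lceil N^{\eta^2}\rceil$ and $A=\lceil N^{\eta^3}\rceil$. Write $X\lessapprox Y$ for $X\le C_\eta N^{C\eta}Y$ with $C$ absolute. We shall prove that if $\min\{R_1,R_2\}\ge N^\eta$, then
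\begin{equation}\label{rec}
\cK(R_1,R_2)\le(\log N)^{C_\eta}A\big[\cK(R_1/K,R_2)+\cK(R_1,R_2/K)\big]+C_\eta N^{\frac1{12}+C\eta}.
\end{equation}
After $O(\eta^{-2})$ iterations one side is shorter than $N^\eta$, and \eqref{base} applies. Since $A^{O(\eta^{-2})}\lessapprox1$, this proves the proposition.

In proving \eqref{rec} we may assume $M\ge N^{-2}$, by \eqref{base}. Errors of size $O(N^{-100})$ are then harmless, and we call them negligible.

Translate so that $I_1$ and $I_2$ are centered at $0$. Adding $\psi_1(x)+\psi_2(y)$ to $\Psi$ amounts to multiplying $f_a,g_b$ by unimodular functions and translating $t$. So we may assume $\Psi(x,0)=\Psi(0,y)=0$. For $|x|\le2R_1$ and $|y|\le2R_2$ we then have
\begin{equation}\label{der}
|\Psi_x|\lesssim R_2,\qquad|\Psi_y|\lesssim R_1,\qquad|\nabla^2\Psi|\lesssim1.
\end{equation}
The rescaled function $\psi(X,Y)=\Psi(R_1X,R_2Y)/(R_1R_2)$ has bounded derivatives on $[-2,2]^2$, and $|\psi_{XY}|\ge1$ there.

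\subsubsection*{Packets}
Expand each $f_a$ and $g_b$ in the frame. Index the terms by \emph{packets} $p=(a,u,\xi)$ and $q=(b,v,\zeta)$, with coefficients $c_p$ and $c_q$. We place $p$ at the point $(x,\xi)=(a+u,\xi)$ and $q$ at $(y,\zeta)=(b+v,\zeta)$. The \emph{weight} of a set of packets is the sum of the $|c|^2$. The total weight is $M$, and normalization has two consequences.
\begin{itemize}
\item[(W1)] The packets with $x$, or with $y$, in an interval of length $\ell\ge R^{-1/2}$ have weight $O(\ell)$.
\item[(W2)] Any partial sum of the expansion, restricted to $[-3,3]$, is a bounded multiple of normalized data. Its squared $L^2$ norm is at most its weight.
\end{itemize}
By \eqref{decay}, the coefficients smaller than $N^{-1000}$ contribute $O(N^{-999})$ to $\|F\|_\infty$ and $\|G\|_\infty$. Their contribution to $\cB$ is negligible, and we discard them.

\subsubsection*{Cells}
We use the \emph{scales} $w_k=K^kR^{1/2}$, $1\le k\le k_*$. Here $k_*=O(\eta^{-2})$ is the least $k\ge1$ with $w_k\ge R_2$. For each scale $w$,
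\begin{equation}\label{Delta}
N^{-2}\le\Delta:=\frac{w}{R_1R_2}\le KR^{-1/2}\le N^{-\eta/3}.
\end{equation}
Tile the $(x,\xi)$-plane by rectangles of size $(w/R_2)\times w$, and the $(y,\zeta)$-plane by rectangles of size $(w/R_1)\times w$. We call these \emph{$w$-cells}. The number of packets in a cell is at most a constant times its area. By \eqref{der}, the function
\[
\Phi=\xi-\zeta-\Psi(x,y)
\]
varies by $O(w)$ on a product of two cells. We say that $p$ and $q$ are \emph{$w$-incident} if $|\Phi|\le C_0w$, where $C_0$ is a large constant.

Sort the packets by the dyadic size of $|c|^2$ and, for every scale, by the dyadic size of the weight of the cell containing them. This gives $(\log N)^{O_\eta(1)}$ classes. Since $\cB^{2/3}$ is a seminorm in each argument, it suffices to treat one class $\PP$ of $p$'s and one class $\QQ$ of $q$'s.

On these classes $|c_p|^2\sim e_1$ and $|c_q|^2\sim e_2$. For each scale $w$ there are numbers $m_1,m_2$ with the following properties. Each $w$-cell carries weight at most $m_1$ from $\PP$, and $\PP$ meets $O(M/m_1)$ such cells. The same holds for $\QQ$ with $m_2$. The associated densities satisfy
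\begin{equation}\label{dens}
d_1=d_1(w):=\frac{m_1R_2}{w^2}\lesssim e_1,\qquad d_2=d_2(w):=\frac{m_2R_1}{w^2}\lesssim e_2.
\end{equation}

\subsubsection*{Two ends}
Divide $I_1$ into $K$ equal intervals $I$, and $I_2$ into $K$ equal intervals $I'$. For $q\in\QQ$, let $n_q(I,w)$ be the number of $w$-cells containing a packet $p\in\PP$ that has $a\in I$ and is $w$-incident to $q$. For each scale, select $A$ intervals $I$ for which $n_q(I,w)$ is largest. Write $q\sim I$ if $I$ is selected at some scale. Define $p\sim I'$ symmetrically. Each packet is related to at most $Ak_*$ intervals.

For $(a,b)\in I\times I'$, split $F=F^\sim+F'$ according to whether $p\sim I'$, and $G=G^\sim+G'$ according to whether $q\sim I$. Then
\[
|FG|\le2|FG^\sim|+2|F^\sim G|+4|F'G'|,
\]
because either $|G|\le2|G^\sim|$, or $|F|\le2|F^\sim|$, or both $|F|\le2|F'|$ and $|G|\le2|G'|$.

We estimate the first term separately on each rectangle $I\times I_2$. Normalized data remain normalized when $R$ decreases. So by (W2), this term contributes $O(Ak_*\cK(R_1/K,R_2)M)$ in total. The second term is treated in the same way on the rectangles $I_1\times I'$.

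For the third term we may fix $I$ and $I'$, since $K^2\lessapprox1$. Let $\cB'$ be the sum over $I\times I'$ formed from the packets in
\[
\PP'=\{p\in\PP:a\in I,\ p\not\sim I'\},\qquad\QQ'=\{q\in\QQ:b\in I',\ q\not\sim I\}.
\]
To prove \eqref{rec}, it remains to show that
\begin{equation}\label{broad}
\cB'\lessapprox R^{1/12}M.
\end{equation}

\subsection{Incidence estimates}
Put
\[
J(w)=\frac1w\sum_{\substack{(p,q)\in\PP'\times\QQ'\\w\text{-incident}}}|c_p|^2|c_q|^2.
\]

\begin{lemma}\label{inc}
For every scale $w$,
\begin{equation}\label{J1}
J(w)^3\lessapprox M^3\min\{d_1/R_1,\ d_2/R_2\}.
\end{equation}
If $w=w_k$ with $k<k_*$, then also
\begin{equation}\label{J2}
J(w)\le C_1J(Kw)+C_1M(Kwd_1d_2)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $n_q$ be the $A$-th largest of the numbers $n_q(\cdot,w)$. For $q\in\QQ'$ we have $n_q(I,w)\le n_q$, so
\begin{equation}\label{Jn}
J(w)\le\frac{m_1}{w}\sum_{q\in\QQ}|c_q|^2n_q.
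\end{equation}
Fix a dyadic $r\ge1$, and let $M_r$ be the weight of $\{q\in\QQ:r\le n_q<2r\}$. We claim that
\begin{equation}\label{cl}
\Delta^{1/2}r^{3/2}\frac{M_r}{\Delta R_2}\lessapprox\frac M{m_1}.
\end{equation}

The map $(x,\xi)\mapsto(x/R_1,\xi/(R_1R_2))$ sends $w$-cells to $\Delta$-squares. The cells counted for $q$ are sent within $O(\Delta)$ of the graph of
\[
\Gamma_q(X)=\zeta/(R_1R_2)+\psi(X,y/R_2).
\]
Divide the $q$'s according to the integer part of $\zeta/(R_1R_2)$. Each square is relevant to $O(1)$ of the parts. It therefore suffices to bound the left side of \eqref{cl} for one part by the number of squares that this part uses. After a vertical translation, the $\Gamma_q$ in one part are bounded in $C^2$.

Since $\Delta R_2\ge R^{-1/2}$, (W1) lets us choose $\gtrsim M_r/(\Delta R_2)$ of these $q$'s whose values of $y/R_2$ are $C\Delta$-separated. Because $|\psi_{XY}|\sim1$, the chosen curves satisfy the hypotheses on $\mathcal F$ in Theorem \ref{furst}.

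For each chosen $q$, take $r$ of the counted cells from each of its $A$ selected intervals. A cell is counted for at most two intervals. So we obtain at least $Ar/2$ squares, and $O(r)$ of them meet any ball of radius $1/K$. By \eqref{Delta}, the two-ends hypothesis holds with $\epsilon_1=4\eta$ and $\epsilon_2=\eta^3/4$. Since $\PP$ meets $O(M/m_1)$ cells, Theorem \ref{furst} gives \eqref{cl}.

It follows that
\[
(rM_r)^3=(r^{3/2}M_r)^2M_r\lessapprox\Delta R_2^2m_1^{-2}M^3.
\]
Summing over the $O(\log N)$ values of $r$ in \eqref{Jn} gives
\[
J(w)^3\lessapprox M^3m_1\Delta R_2^2w^{-3}=M^3d_1/R_1.
\]
The same argument with $p$ and $q$ exchanged completes the proof of \eqref{J1}.

For \eqref{J2}, let $\alpha_1(x,\xi)$ be constant on each $w$-cell, with integral over the cell equal to its weight in $\PP'$. Define $\alpha_2(y,\zeta)$ from $\QQ'$ in the same way. Then $\|\alpha_j\|_2^2\le d_jM$. Put
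\[
\tilde J(r)=\frac1r\int_{|\Phi|\le r}\alpha_1\alpha_2=\frac1\pi\int\frac{\sin r\tau}{r\tau}\iint e^{-i\tau\Psi(x,y)}\hat\alpha_1(x,-\tau)\hat\alpha_2(y,\tau)\,dx\,dy\,d\tau,
\]
with Fourier transforms taken in the second variable. We have $J(w)\lesssim\tilde J(2C_0w)$ and $\tilde J(Kw)\le J(Kw)$.

H\"ormander's $L^2$ estimate \cite{Ho}, applied to $\psi$ and rescaled, bounds the inner double integral by
\[
C|\tau|^{-1/2}\|\hat\alpha_1(\cdot,-\tau)\|_2\|\hat\alpha_2(\cdot,\tau)\|_2.
\]
The multipliers $\sin(r\tau)/(r\tau)$ for $r=2C_0w$ and $r=Kw$ differ by $O((Kw|\tau|)^{1/2})$. By Cauchy--Schwarz and Plancherel,
\[
|\tilde J(2C_0w)-\tilde J(Kw)|\lesssim(Kw)^{1/2}\|\alpha_1\|_2\|\alpha_2\|_2,
\]
which proves \eqref{J2}.
\end{proof}

\subsection{Oscillatory estimates}

\begin{lemma}\label{osc}
Let $w$ be any scale, and put $J_*=J(w_1)+J(w)$. Up to negligible errors,
\begin{align}
(\cB')^4&\lessapprox\frac{RJ_*^4}{d_1d_2},\label{O1}\\
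(\cB')^4&\lessapprox\frac{RMJ_*^3}{d_1}\Big(1+\frac{R_2}w\Big).\label{O2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{decay} and \eqref{der}, the contributions of $p$ and $q$ at $(a,b)$ are concentrated near
\[
t_p(b)=\xi-\Psi(a,b)-u\Psi_x(a,b)\qquad\text{and}\qquad t_q(a)=\zeta+v\Psi_y(a,b).
\]
By Taylor's theorem, $t_p(b)-t_q(a)=\Phi+O(1)$.

For each $(a,b)\in I\times I'$, tile the $t$-axis by \emph{segments} $\sigma$ of length $R^{1/2}$. We say that $p\in\PP'$ \emph{passes through} $\sigma$ if it has the same $a$ and $t_p(b)$ is within $w_1$ of $\sigma$, and similarly for $q\in\QQ'$. By \eqref{decay}, we may omit on each segment the packets that do not pass through it. The total error is negligible.

Let $\omega_1(\sigma)$ and $\omega_2(\sigma)$ be the weights of the $p$'s and $q$'s passing through $\sigma$. A pair $(p,q)$ shares $O(K)$ segments, and it shares none unless it is $w_1$-incident. Thus
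\begin{equation}\label{seg}
\sum_\sigma\omega_1\omega_2\lessapprox w_1J(w_1).
\end{equation}
Plancherel's theorem and the triangle inequality give
\[
\|F'\|_{L^2(\sigma)}^2\lesssim\omega_1,\qquad\|F'\|_{L^\infty(\sigma)}\lesssim R^{-1/4}e_1^{-1/2}\omega_1,
\]
and likewise for $G'$. Hence
\[
\int_\sigma|F'G'|^{3/2}\lesssim R^{-1/4}(e_1e_2)^{-1/4}\omega_1\omega_2.
\]
Now \eqref{O1} follows from \eqref{seg} and \eqref{dens}.

For \eqref{O2}, divide $\PP'$ into \emph{groups}, each consisting of the packets with a given $a$ in a given $w$-cell. The number $Z$ of groups satisfies
\begin{equation}\label{Z}
Zw\lesssim\frac{Mw}{m_1}\Big(1+\frac w{R_2}\Big)=\frac M{d_1}\Big(1+\frac{R_2}w\Big).
\end{equation}
Passing to a subset of $\PP'$ does not increase $J_*$. At a logarithmic cost, we may therefore assume that all groups have weight $\sim\rho_0w$ for some $\rho_0$.

Let $X_{\rho_0}$ consist of the segments with $0<\omega_1\le\rho_0w_1$. For $\rho=2^j\rho_0$ with $j\ge1$, let $X_\rho$ consist of those with $\rho w_1/2<\omega_1\le\rho w_1$. Only $O(\log N)$ of these sets are non-empty. We claim that
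\begin{equation}\label{L2}
\int_{X_\rho}|G'|^2\lesssim\sum_{\sigma\in X_\rho}\omega_2(\sigma)\lessapprox J_*/\rho.
\end{equation}
For $\rho>\rho_0$ this follows from \eqref{seg}. If $\sigma\in X_{\rho_0}$, some $p$ passes through $\sigma$. Every $p'$ in its group is then $w$-incident to every $q$ passing through $\sigma$. Each pair $(p',q)$ arises in this way from $O(K)$ segments. Thus $\rho_0w\sum_{X_{\rho_0}}\omega_2\lesssim KwJ(w)$, as claimed.

Now fix $a$. The map $(b,t)\mapsto(t+\Psi(a,b),\Psi_x(a,b))$ sends segments to horizontal segments in the strip $|s|\lesssim R$, and distinct $b$ give $1$-separated heights. Cover the unit neighborhood of the image of $X_\rho$ by $R^{1/2}$-squares. A tube of width $R^{1/2+\eta^3}$ that meets one of these squares belongs to a packet passing through the corresponding segment. So each square meets $O(\rho w_1/e_1)$ tubes.

Apply \eqref{sob} and Theorem \ref{dec}, and sum in $a$. Since $\PP'$ has weight $O(Zw\rho_0)$,
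\[
\int_{X_\rho}|F'|^6\lessapprox\rho^2w_1^2\cdot Zw\rho_0\lessapprox\rho^3RZw.
\]
Together with \eqref{L2} and H\"older's inequality, this yields
\[
\Big(\int_{X_\rho}|F'G'|^{3/2}\Big)^4\le\int_{X_\rho}|F'|^6\,\Big(\int_{X_\rho}|G'|^2\Big)^3\lessapprox RZwJ_*^3.
\]
Summing in $\rho$ and using \eqref{Z} proves \eqref{O2}.
\end{proof}

\subsection{Proof of \eqref{broad}}
Let $w=w_k$, where $k<k_*$ is the first index with $J(w_k)>2C_1J(w_{k+1})$. If there is no such index, let $w=w_{k_*}$. In both cases $J_*\lesssim_\eta J:=J(w)$.

If $w=w_{k_*}$, then $w\ge R_2$. Since $R=R_1$, \eqref{O2} and \eqref{J1} give $(\cB')^4\lessapprox M^4$.

Otherwise $w<R_2$, and \eqref{J2} gives $J^2\lessapprox M^2wd_1d_2$. Combining this with both bounds in \eqref{J1}, we get
\[
J^{11}=J^6J^3J^2\lessapprox M^{11}\Big(\frac{d_1}R\Big)^2\frac{d_2}{R_2}\,wd_1d_2.
\]
Multiplying \eqref{O2} by the square of \eqref{O1} now gives
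\[
(\cB')^{12}\lessapprox\frac{R^3R_2MJ^{11}}{wd_1^3d_2^2}\lessapprox RM^{12}.
\]
This proves \eqref{broad}, and with it Proposition \ref{bil} and Theorems \ref{local} and \ref{nondeg}. \qed

\section{Decomposition along the roots of $DS$}\label{s3}

The sectors $0\le y\le x$, taken in all admissible coordinates, cover the plane. Using a partition of unity that is homogeneous of degree zero, we may assume that $\phi$ is supported in $\{-x/10\le y\le2x\}$ and that $|\partial^\alpha\phi|\lesssim x^{-|\alpha|}$.

By the theorems of Weierstrass and Puiseux, near the origin and for $x>0$,
\[
P(x,y)=V(x,y)\,x^{d_0}\prod_{j=1}^d(y-\gamma_j(x)).
\]
Here $V$ is analytic with $V(0)\ne0$, and the $\gamma_j$ are convergent complex Puiseux series vanishing at $0$. For every arc $\gamma$ in these coordinates,
\begin{equation}\label{nu}
\nu_\gamma(k)=d_0+\sum_{j=1}^d\min\{k,\operatorname{ord}(\gamma-\gamma_j)\}.
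\end{equation}
In particular $H_\gamma$ is piecewise linear, with finitely many pieces.

Put $\gamma_0=0$ and $U=\{0<x<\epsilon_0,\ -2x/5\le y\le8x\}$, with $\epsilon_0$ small. On $U$ define
\[
W(x,y)=\tfrac18\min_{0\le j\le d}|y-\operatorname{Re}\gamma_j(x)|,\qquad L(x,y)=\frac{xW(x,y)}{|y|}.
\]
Then $W\le8L\le x$.

\begin{lemma}\label{whit}
For $0<\theta<11/36$,
\[
\|\Lambda\|\lesssim\iint_U\min\{1,\ (\lambda|P|LW^2)^{-1/4},\ (\lambda|P|W^3)^{-\theta}\}\,dx\,dy.
\]
\end{lemma}

\begin{proof}
Fix $(x,y)\in U$ with $W>0$. Let $x',y'$ be complex numbers with $|x'-x|\le cL$ and $|y'-y|\le cW$. On this disc $|\gamma_j'|\lesssim|\gamma_j(x)|/x$, so
\[
|\gamma_j(x')-\gamma_j(x)|\lesssim cW\frac{|\gamma_j(x)|}{|y|}\le cW+cW\frac{|y-\gamma_j(x)|}{|y|}\le c|y-\gamma_j(x)|.
\]
If $c$ is small, it follows that $|P(x',y')|\sim|P(x,y)|$ on this polydisc.

Cover the support of $\phi$, up to a null set, by the dyadic rectangles $[\sigma,2\sigma]\times\pm[\tau,2\tau]$ that meet it. They lie in $U$. Quarter each one repeatedly, stopping when the height of a piece $\cR$ is at most $c'\sup_\cR W$, where $c'\ll c$. Almost every point lies in exactly one stopped piece.

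The double of a stopped piece lies well inside one of the polydiscs above. By Cauchy's estimates, Theorem \ref{local} applies to it with $\beta\sim|P|$ and uniform constants. Its parent was not stopped, so its sides are $\gtrsim L(x,y)$ and $\gtrsim W(x,y)$ at each of its points. Thus $\|\Lambda_\cR\|$ is bounded by a constant times the stated integral taken over $\cR$. Summing over $\cR$ proves the lemma.
\end{proof}

Split $U$ into sets $U_j$ according to the index that attains the minimum in $W$. On $U_j$, the value of $\gamma=\operatorname{Re}\gamma_j$ lies between $0$ and $2y$, hence in $[-4x/5,16x]$. So after decreasing $\epsilon_0$, either $U_j$ is empty or $\gamma$ is an arc.

\begin{lemma}\label{low}
Let $(x,y)\in U_j$, and write $W=x^k$ with $k\ge1$. Then
\[
|P|LW^2\gtrsim x^{H_\gamma(k)},\qquad|P|W^3\gtrsim x^{H_\gamma(k)+1+k}.
\]
If $S$ is non-characteristic, then $|P|W^3\gtrsim x^{H_{\tilde\gamma}(k)}$ for an arc $\tilde\gamma$ depending only on $j$.
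\end{lemma}

\begin{proof}
For each $i$ we have $|y-\gamma_i|\ge|y-\gamma|=8W$, and hence also $|y-\gamma_i|\ge\frac12|\gamma-\gamma_i|$. By \eqref{nu}, $|P|W^3\gtrsim x^{\nu_\gamma(k)+3k}$, which implies the second inequality. The first follows because $|y|\le8W+|\gamma|\lesssim x^{\min\{k,m\}}$.

Let $S$ be non-characteristic. If $m=1$, take $\tilde\gamma=\gamma$. If $m>1$, then $x^{n-3}$ occurs in $P(x,\gamma(x)+y)$. So $\nu_\gamma(k)\le n-3$, and we take $\tilde\gamma$ to be a generic line.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Summing over dyadic regions}
The part of $U_j$ where $x\sim2^{-i}$ and $W\sim2^{-l}$, with $1\le i\le l$, has measure $O(2^{-s})$, where $s=i+l$. For any fixed arc $\gamma$, on this part we have
\[
x^{H_\gamma(k)}\sim2^{-\hh s+s\Theta(i/s)},\qquad\Theta(r)=\hh-rH_\gamma\Big(\frac{1-r}r\Big).
\]
The function $\Theta$ is non-negative and piecewise linear on $(0,\frac12]$. If $\mu=0$, each of its pieces has non-zero slope or is a positive constant. So for either value of $\mu$, and every $\vartheta>0$,
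\[
\sum_{1\le i\le s/2}2^{-\vartheta s\Theta(i/s)}\lesssim s^\mu.
\]
Therefore, whenever $0<\vartheta'\le\vartheta$,
\[
\iint_{U_j}\min\{1,(\lambda x^{H_\gamma(k)})^{-\vartheta}\}\lesssim\sum_{s\ge2}s^\mu2^{-s}\min\{(\lambda2^{-\hh s})^{-\vartheta},(\lambda2^{-\hh s})^{-\vartheta'}\}.
\]
Take $\vartheta'<1/\hh$ and split the sum where $2^{\hh s}=\lambda$. The result is at most a constant times
\begin{equation}\label{sum}
\begin{cases}
\lambda^{-1/\hh}(\log\lambda)^\mu&\text{if }\vartheta\hh>1,\\
\lambda^{-1/\hh}(\log\lambda)^{\mu+1}&\text{if }\vartheta\hh=1,\\
\lambda^{-\vartheta}&\text{if }\vartheta\hh<1.
\end{cases}
\end{equation}
By Lemmas \ref{whit} and \ref{low}, $\|\Lambda\|$ is bounded by \eqref{sum} with $\vartheta=1/4$. If $S$ is non-characteristic, the same holds for every $\vartheta<11/36$. This proves (1) and (2a).

Now let $3\le\hh<4$. The same lemmas give
\[
\|\Lambda\|\lesssim\sum_ss2^{-s}\min\{(\lambda2^{-\hh s})^{-1/4},\ (\lambda2^{-(\hh+1)s})^{-\theta}\}.
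\]
Take $\theta>1/4$. Use the first term when $2^s\ge\lambda^{2/(2\hh+11)}$ and the second otherwise. Since $\hh/4<1<\theta(\hh+1)$, both sums are controlled by their terms at the dividing point. We obtain
\[
\|\Lambda\|\lesssim\Big(\lambda^{-\frac{19}{8\hh+44}}+\lambda^{-\frac{2+9\theta}{2\hh+11}}\Big)\log\lambda.
\]
Taking $\theta$ close to $11/36$ proves (2b).

\subsection{Sharpness}
Assume the bound in (3). We may suppose $0<\delta<1$. We use the standard passage to sublevel sets \cite{CCW,CLTT}: majorize the indicator of $[-1,1]$ by a non-negative bump function and apply Fourier inversion. For a small ball $B$ about the origin and all real measurable $S_1,S_2,S_3$, this gives
\begin{equation}\label{sub}
|\{(x,y)\in B:|S-S_1(x)-S_2(y)-S_3(x+y)|\le\varepsilon\}|\lesssim\varepsilon^\delta|\log\varepsilon|^b.
\end{equation}

Fix an arc $\gamma$, let $k$ lie in a compact subset of $[1,\infty)$, and put $e=\min\{k,m\}$. Let $\Gamma=\gamma$ if $k\ge m$, and $\Gamma(x)=x^k$ if $k<m$. For small $\sigma$ and $x\sim\sigma$,
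\[
|\Gamma|\sim\sigma^e,\qquad|\Gamma'|\sim\sigma^{e-1},\qquad|1+\Gamma'|\sim1.
\]
By \eqref{nu}, $|P|\lesssim\sigma^{\nu_\gamma(k)}$ where $|y-\Gamma(x)|\le\sigma^k$. With $c$ small, set
\[
\Omega=\{\sigma<x<2\sigma,\ |y-\Gamma(x)|<c\sigma^k\}.
\]

The vector fields $\partial_x$, $\partial_y$ and $\partial_x-\partial_y$ are transverse to the graph of $\Gamma$. Starting from a point with $x\sim\sigma$ and $|y-\Gamma(x)|<c\sigma^k$, their integral lines reach the graph within distances $O(c\sigma^{k+1-e})$, $O(c\sigma^k)$ and $O(c\sigma^k)$, and $|y-\Gamma(x)|$ decreases along the way. Integrate $P$ from the graph along each of the three fields in turn. This produces a smooth function $S_0$ on $\Omega$ with
\[
DS_0=P,\qquad|S_0|\lesssim\sigma^{\nu_\gamma(k)+3k+1-e}=\sigma^{H_\gamma(k)}.
\]

The set $\Omega$ is connected and meets each line in these three directions in an interval. Since $D(S-S_0)=0$, it follows that $S-S_0=S_1(x)+S_2(y)+S_3(x+y)$ on $\Omega$. Now \eqref{sub} gives
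\[
\sigma^{1+k}\sim|\Omega|\lesssim\sigma^{\delta H_\gamma(k)}|\log\sigma|^b.
\]
Letting $\sigma\to0$, and then varying $\gamma$ and $k$, we obtain $\delta\le1/\hh$.

Finally, suppose that $\mu=1$ and $\delta=1/\hh$. Choose $\gamma$ and an interval $[k_0,k_1]$, lying on one side of $m$, on which $H_\gamma(k)=\hh(1+k)$. Given a small $\varepsilon$, consider the numbers $\sigma=C^{-i}$ for which the solution $k$ of $\sigma^{1+k}=\varepsilon^{1/\hh}$ lies in $[k_0,k_1]$. There are $\sim|\log\varepsilon|$ of them.

Each corresponding set $\Omega$ has measure $\sim\varepsilon^{1/\hh}$, and $|S_0|\lesssim\varepsilon$ on it. On this set $x\sim|x+y|\sim\sigma$. Also $|y|\sim\sigma^m$ if $k\ge m$, and $|y|\sim\varepsilon^{1/\hh}/\sigma$ if $k<m$. For large $C$, the sets therefore have disjoint images under each of $x$, $y$ and $x+y$. A single choice of $S_1,S_2,S_3$ then serves for all of them, and \eqref{sub} forces $b\ge1$. \qed

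\end{document}
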